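# The genus, volume and crossing number of a random polygon

Claude

*Autonomous unpublished manuscript*

**Abstract.** Join $N$ independent uniform points of a cube in cyclic order. We prove that the resulting knot has crossing number of order $N^2$, hyperbolic volume of order $N^{3/2}$, and Seifert genus of order $N^{3/2}\sqrt{\log N}$. The logarithm comes from the Ajtai–Komlós–Tusnády matching theorem.

## 1. Introduction

Let $K=K_N$ be the closed polygon through $N$ independent uniform points of a cube. This is Millett's *random jump* model [Mi]. Write $g(K)$ for its Seifert genus and $\operatorname{cr}(K)$ for its minimal crossing number. Write $\operatorname{vol}(K)$ for the total volume of the hyperbolic pieces of its complement, which is a constant multiple of the simplicial volume.

**Theorem 1.** *There are constants $0<c<C$ such that, with probability tending to $1$,*
$$cN^2\le \operatorname{cr}(K)\le N^2,\qquad cN^{3/2}\le \operatorname{vol}(K)\le CN^{3/2},\qquad g(K)\ge cN^{3/2}\sqrt{\log N}.$$
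*Moreover $\mathbb E\,g(K)\le CN^{3/2}\sqrt{\log N}$.*

**Previous work.** Manin [Ma] proved that the least *area* of a Seifert surface for $K$ has order $\sqrt{N\log N}$, and expressed the hope of applications to the topology of random links. Arsuaga et al. [A] showed that a *projection* of $K$ has order $N^2$ crossings on average, and studied knotting numerically. Neither quantity is an invariant of the knot type.

For vertices on a sphere, a variant not treated here, O'Rourke [O] asked for the growth of the crossing number. I recall the exponent $3/2$ for the volume, and the idea of bounding the volume by a decomposition at scale $N^{-1/2}$, from Thurston's answer to that question.

Knotting with high probability is known for various random walks and for the Petaluma model; see [EZ, EHLN]. For the random jump model I know of no earlier lower bound tending to infinity for any of the three invariants. I also know of no earlier proof that $K$ is knotted with high probability.

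**Outline.** The edges of $K$ are typically $N^{-1/2}$ apart. A minimal surface that avoids them must curve at this scale, so Gauss–Bonnet suggests that its genus is at least $cN$ times its area. The difficulty is that straight segments in a ball form a trivial tangle, which the rest of the knot could undo.

Section 3 finds a braid of $cN$ straight edges that is held in place by incompressible surfaces. Section 4 proves the area inequality for all surfaces in the complement of this braid. Applied to a Seifert surface, it gives the genus (Section 5). Applied to Kahn–Marković surfaces, it gives the volume and crossing number (Section 6).

**Conventions.** The cube is $[-20,20]^3$, and $z$ denotes height. "Whp" means with probability tending to $1$. Surfaces are compact and oriented, and may be disconnected. Maps of surfaces need not be embeddings. We write $\chi_-(P)$ for the sum of $\max(0,-\chi)$ over the components of $P$. Outside Section 3, **Euclidean lengths are measured in the unit $N^{-1/2}$** unless stated otherwise.

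We use standard 3-manifold theory, including Thurston's hyperbolization and Dehn filling theorems. We also use the following results.

**(T1)** [AKT; Ma, Theorem 3.1]. For a $0$-chain in a square, let $FV$ be the least length of a $1$-chain bounding it modulo the boundary of the square. For $m$ independent uniform points of $[0,1]^2$ with independent uniform signs, $\mathbb E\,FV\ge c\sqrt{m\log m}$.

**(T2)** [J, SW]. Let a surface map to a complete nonpositively curved manifold of bounded geometry, spanning disjoint smooth Jordan curves. Suppose every component has boundary, and every simple closed curve with null-homotopic image bounds a disc in the surface. Then the map is homotopic to a branched minimal immersion with the same boundary.

**(T3)** [CS]. If an intrinsic ball $B_r(x)$ in a minimal surface in $\mathbb R^3$ has sufficiently small total curvature $\omega$, then the second fundamental form satisfies $|A|^2(x)\le C\omega/r^2$.

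**(T4)** (Fiala–Hartman; see [BZ]). On a closed surface with total negative curvature $\omega$, possibly singular, the $r$-neighbourhood of $m$ points has area at most $r^2(\pi m+\omega/2)$.

**(T5)** [KM; La; Al, Theorem 1.1; Se]. Every closed hyperbolic 3-manifold has a sequence of closed $\pi_1$-injective minimal surfaces whose principal curvatures tend to $0$ and whose tangent planes equidistribute in the Grassmann bundle.

## 2. Upper bounds

The bound $\operatorname{cr}(K)\le N^2$ is trivial.

Cover the cube by $O(N^{3/2})$ unit lattice cubes $q$. Let $k_q$ be one plus the number of edges passing within distance $10$ of $q$. An edge passes within distance $s\ge1$ of a given point with probability $O(s^2/N)$, and vertex-disjoint edges are independent. So $\mathbb E k_q^p\le C_p$ for every $p$. Resampling one vertex affects $O(\sqrt N)$ cubes, so the Efron–Stein inequality gives
$$\sum_q k_q^p\le C_pN^{3/2}\quad\text{whp}.\tag{1}$$

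Cut each cube by two planes through each edge meeting it and one plane through each vertex in it. Overlay the cuts on common faces, triangulate by coning, and cone the outer boundary to $\infty$. After subdividing near $K$, we obtain a triangulation of the knot exterior with at most $Ck_q^C$ tetrahedra for each $q$. Thus (1) gives $\operatorname{vol}(K)\le CN^{3/2}$ whp.

Let $\psi$ be a real simplicial cocycle representing linking number with $K$. It defines a piecewise affine map to $\mathbb R/\mathbb Z$. Count the normal arcs in a random fibre. Since the Thurston norm of this class is $\max(0,2g-1)$, we get
$$2g(K)-1\le C\sum_{\text{tetrahedra }\Delta}\ \sum_{\text{edges }e\subset\Delta}|\psi(e)|.\tag{2}$$

Define $\psi$ by integrating the Biot–Savart form $\vartheta$ of $K$, after joining each finite vertex to a nearby lattice point. For an edge near $q$, the value of $\psi$ is a linking number of size $O(k_q)$ plus a bounded number of integrals $\int_\ell\vartheta$. Here $\ell$ is a lattice edge or one of $O(N)$ fixed rays to infinity.

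Write $\int_\ell\vartheta=\sum_i\xi_i$, where $\xi_i$ is the Gauss integral of $\ell$ with the $i$th edge of $K$. Exchanging the endpoints of that edge shows $\mathbb E\xi_i=0$. Always $|\xi_i|\le1$. For a lattice edge we also have $|\xi_i|\le C/\text{distance}$, whence $\mathbb E\xi_i^2\le C\log N/N$. So $\mathbb E(\int_\ell\vartheta)^2$ is $O(\log N)$ for lattice edges and $O(N)$ for rays. Cauchy–Schwarz in (2) gives $\mathbb E g(K)\le CN^{3/2}\sqrt{\log N}$.

## 3. A rigid piece of the knot

This section uses the original coordinates.

### 3.1 Lines and pins

Fix a rational $\tau\in(0,1/10)$ with the following property. A closed plane curve of length at most $2\pi(1+\tau^2)$ whose convex hull contains the disc $|x|\le1-\tau^2$ must miss the disc $|x|\le 1/2$. Small $\tau$ work by compactness, since the only limiting curve is the unit circle. Let $B$ be the ball of radius $\tau/10$ about the origin, and let $2B,3B$ be its dilates.

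Put $h=1/\lfloor N^a\rfloor$ and $\sigma=h^3$, where $a>0$ is a small constant. There are four *levels*: the *inner* levels $z=\pm\tau$ and the *outer* levels $z=\pm(\tau+h)$. The region between the inner levels is the *bulk*. The two regions of thickness $h$ are the *layers*. Tile each level by the squares of the grid $\sigma\mathbb Z^2$.

Identify $(x,v)\in\mathbb R^4$ with the line $\{(x+tv,t)\}$, and call $v$ its velocity. The four grids cut $\mathbb R^4$ into open chambers of diameter $O(\sigma)$. Each chamber has volume at least $h^C$, because it is defined by inequalities with integer coefficients of size $h^{-O(1)}$.

Let $\varepsilon$ be a large fixed power of $h$. Let $\mathcal A$ be the set of lines that lie in a chamber meeting the open unit ball and that stay $1000\varepsilon$ away from the grid lines on each level. Then $\mathcal A$ contains at least half of each such chamber.

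For each square met by a line of $\mathcal A$, move its sides inward by $500\varepsilon$. The resulting closed curve is a *pin*.

We will use the identity
$$1-\frac{|x+tv|^2}{1+t^2}=1-|x|^2-|v|^2+\frac{|v-tx|^2}{1+t^2}.\tag{3}$$
The lines of the unit ball through the point $(x+tv,t)$ have velocities filling a disc. Its radius is comparable to the square root of the left side of (3).

### 3.2 Finding these objects in $K$

A *lock* is a ball $U$ containing a polygonal knotted arc, together with a disjoint diameter called the *thread*. We require that the thread is not homotopic, relative to its endpoints and in the complement of the arc, into $\partial U$.

Locks exist. The meridian does not generate the trefoil group, so some arc has this property. We may unknot that arc by crossing changes and straighten it by a PL homeomorphism. Fix one lock, and use copies of radius $\varepsilon$ and their small perturbations.

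Let $Q_+=[-10,10]^2\times[2\tau,10]$, and let $Q_-$ be its mirror image in $z=0$. In $Q_\pm$ place lock balls $U_1^\pm,U_2^\pm,\dots$, with vertical threads, on a lattice of spacing $3\varepsilon$ in $[-1,1]^2\times\{\pm5\}$. For each pin $p$, take a ball $Q_p$ of radius $10\varepsilon$ centred on $p$, with a concentric lock ball.

The boundaries of $Q_\pm$ and of the $Q_p$ are the *walls*. The part of $S^3$ outside all these balls is the *middle region*.

Put $w=\lceil\log^3N\rceil$. A subpath of $K$ is *isolated* if no other edge within $w$ steps of it meets a lock ball that the subpath ties or threads. In the next lemma, each subpath meets those balls only in the stated arcs.

**Lemma 2.** *If $a$ is small, then whp $K$ contains the following isolated subpaths.*

1. *For each $i$ and each sign, a path in $Q_\pm$ that ties the lock in $U_i^\pm$ and, if $i>1$, threads $U_1^\pm$.*
2. *For each pin $p$, a path that ties the lock in $Q_p$, runs once around $p$ within distance $\varepsilon$, and returns to thread that lock.*
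3. *A path that threads a lock in $Q_+$, descends along a segment close to $\{(5,0)\}\times\mathbb R$, and threads a lock in $Q_-$.*
4. *A family of $n\ge cN$ paths like the one in (3), but descending along lines of $\mathcal A$. Every $w$ consecutive edges contain one of them.*

*We may condition on all the remaining data so that the $n$ lines in (4) are independent, with a common density bounded above and below on $\mathcal A$. The other edges meeting $|z|\le2\tau$ are then fixed.*

*Proof.* Each path in (1)–(3) is obtained by prescribing boundedly many vertices to within $c\varepsilon$. Choose no vertex with $1\le|z|\le2$, and put the first and last vertices at distance at least $1$ from the relevant lock balls. The path occurs at a given position with probability at least $\varepsilon^C$. It is then isolated with probability $1-O(w\varepsilon^2)$. There are $cN/w$ independent trials, and only $\varepsilon^{-O(1)}$ paths are required. So all occur whp if $a$ is small.

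For (4), divide the vertices into blocks $v_0,\dots,v_7$. Call a block a candidate if the following hold:

- $v_0,v_1,v_2,v_3$ lie in $Q_+$, at heights in $[7,8]$, $[7,8]$, $[3,4]$, $[1,2]$ respectively;
- $v_1v_2$ threads one lock ball and meets no other;
- $v_7,v_6,v_5,v_4$ satisfy the mirror conditions;
- the line $v_3v_4$ belongs to $\mathcal A$.

This has probability at least $c$.

Condition on the set of candidates and on all vertices except those of their threads. The threads are then independent, and each chooses a given ball with probability $O(\varepsilon^2)$. Any edge meets $O(1/\varepsilon)$ of the balls $U_i^\pm$. Reveal the threads in a stretch of $3w$ edges one at a time. The probability that $s$ of them choose a ball already met in that stretch is at most $(Cw^2\varepsilon)^s$. So whp every stretch of $w$ edges contains at least $cw$ candidates, all but $O(1)$ of them isolated.

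Finally, the three edges incident to $v_3$ or $v_4$ in a candidate meet no lock ball. So none of our selections depends on the positions of these two vertices. Conditioning on everything else proves the last assertion. ∎

The $n$ descending segments in (4) are the *strands*. The one in (3) is the *extra strand*. The parts of the paths in (2) that follow the pins through the middle region are the *pin arcs*. Whp each chamber meeting the unit ball contains at least three strands.

### 3.3 The walls can be made incompressible

**Lemma 3.** *After an isotopy of $K$, all walls are incompressible in the knot exterior. The strands, the extra strand and the pin arcs do not move. All moved points end in thin collars of the walls. Each arc removed from the middle region is homotopic into a wall, within that region and in the complement of the strands, the extra strand and the pin arcs.*

*Proof.* First let $a_1,a_2$ be disjoint proper arcs in a ball $Q$. Suppose they meet a lock ball $U\subset Q$ exactly in its knotted arc and its thread. We claim that no disc in $Q$ separates them.

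Indeed, linking number with $a_1$ defines a retraction of $Q\setminus(\operatorname{int}U\cup a_1)$ onto $\partial U\setminus a_1\simeq S^1$. A separating disc would make $a_2$ homotopic into $\partial Q$ in the complement of $a_1$. Retracting this homotopy would contradict the definition of a lock.

Now suppose that a wall $\partial Q$ has a compressing disc. We will find a ball $W$ cut off by the disc that contains none of the following: a strand, the extra strand, a pin arc, a selected lock arc or thread, another wall. We then push $W$, with the arcs it contains, through the wall into a thin collar. This reduces the number of intersections of $K$ with the walls, so the process ends.

Suppose the disc lies in $Q$. By Lemma 2(4), each arc of $K\cap Q$ spans fewer than $w$ original edges. Previously moved points miss the lock balls. So isolation allows us to apply the claim above. It shows that all selected lock arcs and threads in $Q$ lie on one side of the disc. Let $W$ be the other side.

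Suppose instead that the disc lies in the middle region. It divides $S^3\setminus\operatorname{int}Q$ into two balls. The strands, the extra strand, and those of $Q_\pm$ different from $Q$ form a connected set, so they lie in one of the two. Let $W$ be the other. Each pin links a cycle formed by a strand and the extra strand, closed up in $Q_\pm$. So no pin arc lies in $W$, and hence no other ball $Q_p$ does. The last assertion of the lemma holds because $W$ is a ball. ∎

Let $\mathcal E$ be the resulting knot exterior, and $\mathcal E_0$ its part in the middle region.

Consider the slab $[-3,3]^2\times[-2\tau,2\tau]$. There is a map $\Phi$ from the middle region minus the extra strand onto the slab, as follows. It retracts the outside of the slab to its side, and takes $\partial Q_\pm$ to its top and bottom. Near each pin $p$ it collapses $Q_p$ to a point and straightens the pin arc onto $p$. Elsewhere it is the identity. It can be chosen semialgebraic, with bounded complexity near each pin and outside the slab.

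Let $Z$ be the double cover of the slab branched along the strands. Then $Z\cong S\times I$, where $S$ is a surface with boundary. We also call the lifted pins "pins". A *cell* is a component of a lifted level minus its pins. Cells are $\pi_1$-injective and have negative Euler characteristic.

### 3.4 The pins fill

**Lemma 4.** *Whp the following hold.*

*(a) In each layer, the pins of its two levels together fill $S$. Consequently, in the universal cover of the layer, the stabilizers of two distinct lifted cells intersect in the trivial group or in a cyclic group. That group is generated by a component of $\partial S$ or by a pin bordering both cells.*

*(b) No pin on one inner level is isotopic in $S$ to a pin on the other.*

*(c) Let $\gamma$ be an inner pin in $\mathbb R^3$, or the horizontal circle of radius $1+\tau^2$ about the axis on an inner level. No closed curve meeting $3B$ has both length at most that of $\gamma$ and the same linking numbers mod $2$ with the $n$ lines.*

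*Proof.* (a) Whp the parameters of any two strands differ by at least $N^{-0.6}$. Suppose strands $i,j$ pass through the same squares on both levels of a layer. Let $\Delta(t)$ be their horizontal difference at height $t$. Then $|\Delta|=O(h^3)$ and $|\Delta'|=O(h^2)$ in the layer. We claim that some strand avoids both squares and crosses the moving segment $[i,j]$ exactly once in the layer.

For most $t$ in the middle half of the layer we have $|\Delta(t)|\ge chN^{-0.6}$, and the left side of (3) is at least $ch^2$ along the segment. So through each point of the segment, a set of measure at least $ch^2$ of velocities $u$, taken relative to strand $i$, gives lines in $\mathcal A$ with
$$|\det(u,\Delta(t))|\ge ch|\Delta(t)|.$$
Such a line is at distance at least $ch^2\gg\sigma$ from strand $i$ on both levels. A second crossing would force $|\det(u,\Delta(t))|\le|\Delta'||\Delta(t)|$, so there is none.

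Parametrize these lines by $t$, by $u$, and by the proportional position along the segment. The Jacobian is at least $ch|\Delta(t)|$, so they have measure at least $ch^5N^{-0.6}$. A union bound over pairs proves the claim.

It follows that no arc from $i$ to $j$ can be transported through the braid so as to lie in a square on both levels. Such an arc, closed up by the straight segment, would have winding number zero about the third strand on both levels. But that winding number changes by one.

Now take a simple closed curve in the punctured fibre that encloses at least two strands and can be isotoped off the pins of both levels. On each level, it either lies inside a pin or encloses a union of pins.

Suppose it lies inside a pin on one level. Replacing it if necessary by a pin that it encloses on the other level, we contradict the previous paragraph. So the set of strands it encloses is a union of squares on both levels.

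Any two chambers meeting the unit ball are joined by a chain of such chambers in which consecutive ones differ on only one level. Hence the curve encloses every strand. Thus the pins fill the punctured disc, and their lifts fill $S$. For the statement about stabilizers, realize the pins as geodesics: a closed geodesic common to two distinct closed cells must be a pin or a boundary component.

(b) Take a strand inside the pin. By (3), on at least one inner level its square contains strands with velocities differing by a constant. These strands pass through different squares of the other inner level.

(c) Suppose $\gamma$ is a pin. Then all strands through its square pass within $4\sigma$ of one point of $3B$. So the square is within distance $1/2$ of the axis. It therefore contains strands with velocities differing by a constant, which is a contradiction.

Suppose $\gamma$ is the circle. Then the convex hull of the curve meets every line. Using the nearly vertical lines, the convex hull of its vertical projection contains a disc of radius $1-o(1)$ about the origin. This contradicts the choice of $\tau$. ∎

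## 4. The area inequality

From now on the unit of length is $N^{-1/2}$. A "line" means one of the $n$ complete lines containing the strands.

For large $R$ put $\eta=R^{-10}$. A point is *$R$-good* if the following hold in the ball of radius $10R$ about it.

- **(G1)** Distinct lines are at least $\eta$ apart.
- **(G2)** Lines making an angle at most $R^{-1.9}$ are at least $R^{-0.9}$ apart.
- **(G3)** Every triangle of area at least $R^{0.04}$ is crossed by a line at an angle at least $c_0$ to its plane.

Here $c_0$ is a small absolute constant.

To *reduce* a mapped surface means to apply a sequence of the following operations: homotopy relative to the boundary, surgery along a simple closed curve with null-homotopic image, and deletion of a sphere component. None of these increases $\chi_-$ or the total genus.

**Proposition 5.** *For each sufficiently large fixed $R$, whp the following holds for every surface $P$ mapped to $Z\setminus\mathrm{pins}$. Suppose that, outside thin collars of the top and bottom of $Z$, its boundary consists of at most $\kappa$ straight segments of length at most $1$. Then $P$ reduces in $Z\setminus\mathrm{pins}$ to a surface whose area over the $R$-good points of $B$ is at most*
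$$C_R\,(\chi_-(P)+\kappa).$$

### 4.1 Good points

Fix a line and a ball of radius $L$. The probability that another random line makes an angle at most $\theta$ with it, and comes within distance $d$ of it in the ball, is at most
$$C\theta^2d(d+\theta L)/N.\tag{4}$$

Near each point of $3B$, the velocities allowed by $\mathcal A$ fill a fixed disc up to a set of measure $o(1)$. So a triangle of area $A$ is crossed as in (G3) with probability at least $cA/N$ by each line. A union bound over a net of triangles shows that (G3) fails with probability at most $R^C\exp(-cR^{0.04})$.

Call a point *very good* if all points within distance $5R$ are $R$-good. By these estimates, a point of $2B$ is very good with probability tending to $1$ as $R\to\infty$.

The lines meeting $3B$ form a set of probability bounded away from $1$. Their joint law therefore has bounded density with respect to the corresponding Poisson process. Since velocities are bounded, under the Poisson law goodness has range of dependence $O(R)$ within each horizontal plane.

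**Lemma 6.** *Let $R=N^b$ with $b>0$ small and fixed. Whp there is a smooth $1$-Lipschitz function $\varphi\ge0$ that vanishes on $B$, equals $c_b\sqrt N$ outside $2B$, and has gradient supported on $R$-good points.*

*Proof.* Whp (G3) holds at every point of $2B$. A failure of (G1) or (G2) comes from a pair of lines at some angle $\theta$ approaching within $d=R^{-10}$ or $d=R^{-0.9}$ respectively.

Put $s_j=R^{1+j/2}$. Assign the pair to class $j\ge1$ if $s_j\le d/\theta<s_{j+1}$, and to class $0$ if $d/\theta<s_1$. Its *obstacle* is the $2$-neighbourhood of the set of points at which it violates goodness. An obstacle of class $j$ has diameter $O(s_{j+1})$.

Consider a ball of radius $L=s_{j+2}$. By (4), the expected number of obstacles of class at least $j$ meeting it is at most
$$Cd^4(L/s_j)^3\le CR^{-0.6}.$$
For $j=0$ there is an additional term $CL^3R^{-10}=CR^{-4}$.

Regard pairs as edges of a graph on the lines. Applying (4) one edge at a time, the expected number of $k$-edge forests made of such pairs is $O_k(R^{-0.6k})$. A graph with many edges contains a large forest. So there is a constant $k_0=k_0(b)$ such that whp every ball of radius $s_{j+2}$ centred in $2B$ meets at most $k_0$ obstacles of class $j$.

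Let $J=O(1/b)$ be the largest index for which $s_{J+2}$ is at most half the radius of $B$. By the first-moment bound, whp no obstacle of class greater than $J$ meets $2B$.

Call the length of a path outside all obstacles its *cost*. We claim that a path in $2B$ that avoids the classes greater than $j$ and travels distance $s_{j+2}$ has cost at least $c_js_{j+2}$. This is clear for $j=-1$. For the inductive step, the path has a subpath that avoids class $j$ and travels distance $s_{j+2}/(2k_0+2)$. Divide that subpath into pieces travelling distance $s_{j+1}$, and apply the claim for $j-1$.

Hence every path from the $1$-neighbourhood of $B$ to the $1$-neighbourhood of $\partial(2B)$ costs at least $c_b\sqrt N$. Take the cost distance from the former set, truncate it at $c_b\sqrt N$, and mollify at scale $1$. ∎

### 4.2 Minimal surfaces

Let $X$ be the double cover of $\mathbb R^3$ branched along the lines. It has cone angle $4\pi$ along them. Smooth each cone in an arbitrarily thin tube, keeping the product structure along the line. This gives a complete metric of nonpositive curvature and bounded geometry, with a $1$-Lipschitz projection to $\mathbb R^3$. We may assume that the given boundary segments are geodesics.

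The group $\pi_1X=\pi_1S$ is free. Also, $X$ deforms into the open bulk, fixing the part over $3B$ and keeping its complement outside that part. So reductions carried out in $X$ can be carried out in the bulk, away from the pins.

**Lemma 7.** *Let $x$ be a point of a branched minimal surface in $X$ lying over an $R$-good point. Suppose its intrinsic $2R$-ball is a disc missing the boundary. Then that ball has total curvature $\omega\ge R^{-1000}$, where each branch point counts at least $2\pi$.*

*Proof.* Suppose not. We first find a point $x'$ within distance $1$ of $x$ that is at least $\eta/10$ from every line.

If there were none, by (G1) the intrinsic unit ball would stay within $\eta/10$ of a single line. The squared distance to that line has Laplacian at least $2$ on the surface, and gradient at most $\eta$. The unit ball has area at least $\pi$ and perimeter at most $2\pi+\omega$. This contradicts the divergence theorem.

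Let $D$ be the disc of radius $R$ about $x'$ in its tangent plane, viewed in $\mathbb R^3$. Put $\zeta=R^{-100}$. Call a line *shallow* if it comes within $\zeta$ of $D$ and makes an angle at most $R^{-12}$ with it. By (G1), the shallow lines project to disjoint chords of $D$, each at least $\eta/20$ from $x'$.

Let $\Omega$ be the complementary region containing $x'$, intersected with the concentric disc of radius $R/2$. At most two chords bound $\Omega$, since each cuts off more than a third of $\partial D$. If $\Omega$ had area less than $R^{0.05}$, there would be two such chords, at distance $O(R^{-0.95})$ and angle $O(R^{-1.95})$. This contradicts (G2).

So $\Omega$ has area at least $R^{0.05}$ and inradius at least $cR^{-0.95}$. Shrink it by half about its incentre and apply (G3). We get a line $\ell$ crossing $\Omega$ at an angle at least $c_0$, at a point $p$ at distance at least $cR^{-0.95}$ from $\partial\Omega$.

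For a line that is not shallow, the part of $D$ within $\zeta$ of it subtends an angle $O(\zeta R^{12}/\eta)=O(R^{-78})$ at $x'$. By (G1) there are $O(R^{33})$ relevant lines. So we can choose two segments in $D$ starting at $x'$ with these properties:

- they pass on opposite sides of $p$, within angle $R^{-20}$ of its direction;
- they have length $|p-x'|+\eta/4$;
- they stay at least $\zeta$ from every line.

By (T3), $|A|\le C\sqrt\omega/\zeta$ at points of the intrinsic $R$-ball about $x'$ that are $\zeta/2$ from all lines. So the intrinsic geodesics with these two initial directions follow the segments to within $R^{-300}$.

Their endpoints are joined in the surface by a path of length at most $R(2R^{-20}+\omega)$. That path stays away from all lines, because the endpoints are at least $c\eta$ from them. The resulting loop projects to a loop linking $\ell$ once. But a null-homotopic loop in $X$ projects to a loop with even linking number with every line. This is a contradiction. ∎

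**Lemma 8.** *Let $P\to X$ have total genus $G$. Suppose its boundary consists of $m$ geodesic segments, and that those meeting the preimage of $3B$ have length at most $1$. Then $P$ reduces to a surface whose area over the $R$-good points of $2B$ is at most $R^{C}(G+m)$, with $C$ absolute.*

*Proof.* Perform surgeries as long as possible. Closed components disappear, because $\pi_1X$ is free. Attach collars of negligible area so that the boundary becomes a union of disjoint smooth Jordan curves of total curvature at most $4m$. Now apply (T2). By Gauss–Bonnet, the double of the resulting surface has total negative curvature $O(G+m)$.

Pass to a finite cover with no essential loops shorter than $10R$. All quantities below scale by the degree.

Points over $2B$ within intrinsic distance $2R$ of the boundary lie within $3R$ of at most $m$ chosen points. Among the remaining points over good points of $2B$, take a maximal $4R$-separated set. By Lemma 7 it has at most $CR^{1000}(G+m)$ elements. Now apply (T4). ∎

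### 4.3 Using the pins

Put $\Lambda=\exp(h\sqrt N\log^3N)$.

**Lemma 9.** *A surface $P$ as in Proposition 5 reduces to the union of two parts. One part misses the preimage of $3B$. The other satisfies the hypotheses of Lemma 8 with*
$$G\le\chi_-(P),\qquad m\le\Lambda^C(\chi_-(P)+\kappa).$$
*Over $3B$, the boundary of the second part is the original boundary of $P$.*

*Proof.* **Word lengths.** Fix a layer. On its inner level, cut along parallel rays from the branch points. The dual graph $\Gamma$ is a spine of $S$. A horizontal unit segment on that level has word length at most $N$ in $\Gamma$. Each edge of $\Gamma$ is represented by $N^{O(1)}$ unit segments.

We claim that every unit segment in the layer has word length at most $\Lambda^C$. Push the segment one unit towards the inner level, keeping it taut in the punctured horizontal planes. Since velocities are bounded, this involves only the lines within bounded distance. Whp there are $O(\log N)$ of these.

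The number of straight pieces changes only when three of the moving points become collinear. This happens $O(\log^3N)$ times, and each time the number at most doubles. There are $O(h\sqrt N)$ unit steps, which proves the claim.

So each cell group of the layer is represented by a based Stallings graph [St] immersed in $\Gamma$, with at most $\Lambda^C$ edges. By Lemma 4(a), each off-diagonal component of a fibre product of two such graphs has rank at most one. A reduced path in such a component reads a word
$$u\,\gamma^k\,u',\qquad |u|,|u'|\le\Lambda^C,\tag{5}$$
where $\gamma$ is a pin or a component of $\partial S$. If one of the two cells is on the inner level, any such pin is an inner pin.

**Simplifying the intersection with the inner level.** Make $P$ transverse to the levels. A null-homotopic circle of intersection is null-homotopic in its cell, so we can remove it by surgery. The part $P'$ of $P$ in the layer then has $\chi_-(P')\le\chi_-(P)$ and $O(\kappa)$ corners.

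Each side of $P'$ on a level lies in a cell. Represent it by a reduced path in the Stallings graph of that cell, cyclically reduced if it is a circle. At corners we add connecting paths to the base points. These connecting paths and the sides on $\partial P$ contribute at most $\Lambda^C\kappa$ *exceptional* letters.

Project $P'$ to $\Gamma$. The preimages of the edge midpoints include disjoint arcs that pair up all the boundary letters. Call such an arc *removable* if both its ends are unexceptional letters on the inner level that traverse the same edge of the same Stallings graph. A removable arc joins a lifted cell to itself, so it is homotopic into that cell. Push all removable arcs through the inner level. This avoids the pins. Again remove null-homotopic circles by surgery.

The new intersection with the inner level reads the letters at the ends of the remaining arcs. At most $\Lambda^C\kappa$ of these arcs have an exceptional end.

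Set aside the components of $P'$ that are annuli without corners. The other remaining arcs fall into $O(\chi_-(P)+\kappa)$ parallel families. Since the sides are reduced, each family reads a reduced path in an off-diagonal component, and hence a word (5). For the same reason, an annulus with both ends on levels either disappears or has ends that are powers of a pin or of a component of $\partial S$. Call such circles *peripheral*.

**Long powers.** We represent each $\gamma^k$ by a single geodesic segment of $X$. Realize $\gamma$ as a lift of one of the curves in Lemma 4(c). That curve acts as an isometry of the universal cover $\widetilde X$, through the orbifold fundamental group.

The set of points it displaces by at most its length is convex and contains the lifted curve. By Lemma 4(c), this set misses the preimage of $3B$. So the geodesic representing $\gamma^k$, based on the curve, also misses that preimage. The same is true of the geodesic homotopy to it.

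Treat both layers in this way, and consider the part of $P$ in the bulk. It has $\chi_-\le\chi_-(P)$, and its closed components reduce away. By Lemma 4(b), an annular component with two peripheral ends is homotopic into a neighbourhood of one pin or of the side of $Z$. So it can be moved off the preimage of $3B$.

On the other components, the number of peripheral circles is at most $3\chi_-(P)$ plus the number of other boundary circles. Representing the words (5) as described gives the bound on $m$. ∎

### 4.4 Proof of Proposition 5

It remains to remove the factor $\Lambda^C$. Take $R_1=N^b$ and the corresponding function $\varphi$ from Lemma 6. Start with the second part provided by Lemma 9.

Apply Lemma 8 with $R_1$. Consider an interval of values of $\varphi$ of length $T$, lying below the values taken on all the boundary segments that we have added. By the coarea formula, there is a regular value $t$ in this interval such that:

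- the level curve $\{\varphi=t\}$ on the surface has length at most $3R_1^C(G+m)/T$;
- it meets the original boundary at most $3\kappa$ times.

The level curve lies over $R_1$-good points. By (G1), its closed components shorter than $R_1^{-10}/10$ can be removed by surgery with small discs. Replace the other components by geodesic polygons with sides of length at most $1$, and keep the subsurface $\{\varphi\le t\}$.

Everything left behind, including the tracks of these homotopies, lies over $\{\varphi\ge t-1\}$. The genus has not increased. If $T$ is a sufficiently large absolute power of $R_1$, the new number of boundary segments satisfies
$$m'\le \tfrac12(G+m)+C\kappa.$$

We can repeat this $c_b\sqrt N/T$ times without reaching $B$. Choose $b$ so small that $T\le N^{a/2}$. The number of repetitions is then much larger than $\log\Lambda$, so we end with $m\le C(\chi_-(P)+\kappa)$. A last application of Lemma 8, with the fixed value $R$, proves the proposition. ∎

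## 5. The genus

**From a Seifert surface to a surface in $Z$.** Take a minimal genus Seifert surface in $\mathcal E$. By Lemma 3 we may isotope it so that its circles of intersection with the walls are essential. Keep those components of its intersection with $\mathcal E_0$ that meet the knot. For each arc removed from the middle region in Lemma 3, add the disc that homotopes it into a wall.

The result has $\chi_-\le2g$, where $g=g(K)$. It has $O(g+N^{3/2})$ boundary circles, since the original polygon meets the walls at most $N^{3/2}$ times. With suitable orientations, its boundary in $B$ is the original polygon.

Map this surface to the slab by $\Phi$. Each original edge contributes $O(\sqrt N)$ unit boundary segments. Along the extra strand and the pin arcs, use untwisted parallel copies, moving any twisting into the collars of the walls. Cone each maximal boundary arc or circle in the collar of a ball $Q_p$ to the point $\Phi(Q_p)$.

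Now take the induced double cover. We obtain a surface $P\to Z$ that meets the pins only at $O(g+N^{3/2})$ cone points.

The preimage of the levels is a graph in $P$, together with circles. Its vertices are cone points and points of $\partial P$. Suppose a complementary region is a disc with at most two sides, none on $\partial P$. Push it vertically across the level, which deletes its sides. When no such region remains, Euler's formula bounds the number of edges by $C(g+N^{3/2})$.

Delete small neighbourhoods of the cone points. Each new boundary curve can be made polygonal in the complement of the pins, with a number of sides comparable to the valence of that point.

Thus Proposition 5 applies with $\chi_-+\kappa\le C(g+N^{3/2})$. Projecting to $\mathbb R^3$, we obtain a surface whose boundary in $B$ is $2K$ and whose area over the good points of $B$ satisfies
$$A_{\rm good}\le C(g+N^{3/2}).\tag{6}$$

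**Slicing.** We follow the slicing method of [Ma], with a correction for the points that are not good. Fix a cube of side $c\sqrt N$ inside $B$, and let $D_t$ be its slice at height $t$. Tile $D_t$ by squares of side $R$. Call a square bad if its centre is not very good.

For $x\in D_t$, let $r(x)$ be one plus the largest size of a connected set of squares that contains $x$ and is at least half bad. Fix $R$ large. By Section 4.1 and a union bound over connected sets, $r(x)$ has an exponential tail. A path in $D_t$ from $x$ to $y$ has length at least $c|x-y|-Cr(x)$ over good points.

For almost every $t$, the slice of our surface contains paths joining the points of $2(K\cap D_t)$ to points of opposite sign or to $\partial D_t$. Straightening these paths gives a filling. So the coarea formula yields
$$A_{\rm good}\ge c\int FV(K\cap D_t)\,dt-C\int\sum_{x\in K\cap D_t}r(x)\,dt.\tag{7}$$
By Cauchy–Schwarz and the moment bounds for $k_q$, the last integral has expectation $O(N^{3/2})$ on the event of Lemma 2. So it is $o(N^{3/2}\sqrt{\log N})$ whp.

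To estimate the first integral, return briefly to the original units and condition as in Lemma 2. The position of each strand at height $t$ has density bounded below on $D_t$. After further conditioning, whp $K\cap D_t$ is a fixed chain plus $m\ge cN$ independent uniform points $x_i$ of one sign.

Take independent copies $x_i'$. The triangle inequality gives
$$2\,\mathbb E\,FV(K\cap D_t)\ge\mathbb E\,FV\Big(\sum_{i\le m}[x_i]-[x_i']\Big)\ge c\sqrt{N\log N}.$$
The last step is (T1), since balancing $2m$ random signs changes $O(\sqrt m)$ of them on average.

Changing one strand changes $\int FV\,dt$ by $O(1)$. So its variance, given the conditioning of Lemma 2, is $O(N)$. It is therefore at least $c\sqrt{N\log N}$ whp.

In the unit $N^{-1/2}$ this is $cN^{3/2}\sqrt{\log N}$. Now (6) and (7) give $g(K)\ge cN^{3/2}\sqrt{\log N}$ whp. ∎

## 6. Volume and crossing number

### 6.1 An auxiliary hyperbolic manifold

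Let $Y$ be the part of $Z$ between the outer levels, with the pins and the side removed. Let $M$ be its double along the outer cells. So $M$ is $\operatorname{int}S\times S^1$ minus curves on six levels, and it contains a copy of $Z\setminus\mathrm{pins}$.

The cells are incompressible and cut $M$ into copies of $S\times I$. Hence $M$ is irreducible.

An incompressible torus meeting the cells minimally is cut by them into essential annuli. Every level borders a layer, so by Lemma 4(a) all circles of intersection are peripheral in their cells. By Lemma 4(a,b), each annulus runs along the side or joins the two sides of one pin. So the torus is boundary parallel.

Since $M$ is atoroidal with more than three ends, it is not Seifert fibred. So it is hyperbolic, of some finite volume $V$.

We may take the reflection and the covering involution to be isometries. Then $Y$ has totally geodesic boundary. The doubled strands are disjoint closed geodesics $\gamma_1,\dots,\gamma_n$, which form the fixed set of the covering involution.

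### 6.2 Comparison with the knot exterior

The next construction is a form of the projection to a Bass–Serre tree used in [Ag, B+].

Consider a compact oriented 3-manifold with specified disjoint connected boundary subsurfaces, called *ends*, which cover its boundary apart from annuli. Take alternating real chains on tuples of points and lifted ends of the universal cover, modulo the fundamental group. Give them the $\ell^1$ norm.

A triangulation gives a *fundamental class* in this complex: cone each end to the vertex representing it, and cone each annulus to an adjacent end. Equivalently, we may collapse an end to its vertex. For $\mathcal E$ the only end is the boundary torus, and this class has norm at most $C\operatorname{vol}(K)$.

**Lemma 10.** *There is a linear map $\xi\mapsto u_\xi$ from $3$-chains of $\mathcal E$ to functions on $M$ with*
$$\|u_\xi\|_{L^1}\le C\|\xi\|,\qquad \int_M|\nabla u_\xi|\le C\|\partial\xi\|,$$
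*where $C$ is absolute. Integer chains give integer-valued functions, and fundamental cycles give $u_\xi=1$.*

*Proof.* **Restriction to a piece.** Cut a manifold along an incompressible surface $F$ with no disc or annulus components, and choose one piece. Regard the adjacent components of $F$ as ends of that piece. In our applications the only ends meeting $F$ are tori. Their lifts trace out lines in the dual tree, and we orient these lines equivariantly.

For each lift of the piece, define a projection as follows. It fixes the interior points and the ends of that lift. It sends any other point or end to the lift of $F$ leading towards it. For a torus meeting $F$, use the forward end of its line.

Sum these projections over all lifts of the piece. Because the dual graph is a tree, a tuple of at least three entries has distinct images under at most one projection. So in degrees at least $2$ the sum does not increase norms and commutes with the boundary map.

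The sum preserves fundamental classes. To see this, evaluate it on a triangulation containing $F$ as a subcomplex, with the tori coned off. Simplices outside the piece degenerate. What remains is the triangulation of the piece, with $F$ collapsed and each annulus coned to an adjacent end.

**Passing from $\mathcal E$ to $Y$.** By Lemma 3 we may restrict from $\mathcal E$ to $\mathcal E_0$. Next lift to the double cover and apply $\Phi$. The target is $Z\setminus\mathrm{pins}$, whose ends are its top, its bottom and the pin tori. This step at most doubles norms.

It also preserves the fundamental class. Indeed, $\Phi$ has degree one, and the cone on each annulus that gets filled in is homologous to the solid tube filling it. Finally, restrict to $Y$ by cutting along the outer cells.

**Straightening.** In the Klein model, $\widetilde Y$ is convex and is bounded by disjoint planes. Represent each boundary plane by its pole and each torus end by its ideal point. Replace each tuple by the linear simplex it spans, intersected with $\widetilde Y$.

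The result is contained in the simplex truncated by the planes polar to its own vertices. That is the convex hull of boundedly many points of the closed ball. So its volume and the areas of its faces are bounded by absolute constants.

Let $u_\xi$ be the signed multiplicity with which these simplices cover $Y$, extended to $M$ by reflection. The two bounds and integrality follow.

For a cycle, $u_\xi$ is a constant depending only on the homology class. Evaluate it on a fine triangulation of a large compact core of $Y$. The cones lie in the cusps or outside $\widetilde Y$, so the constant is $1$. ∎

Together with Section 2, this gives, whp,
$$V\le C\operatorname{vol}(K)\le C'N^{3/2}.\tag{8}$$

### 6.3 Nearby strands are nearby in $M$

Define a graph $\mathcal G_0$ on the strands. Join two strands if they pass within distance $1$ of each other at a point of $\frac12B$, and choose one such point. Call the edge *good* if the unit lattice cube containing that point has very good centre.

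**Lemma 11.** *Whp, $\displaystyle\sum_{ij\ \mathrm{good}}\operatorname{dist}_M(\gamma_i,\gamma_j)\le C_RV$.*

*Proof.* For a good edge $ij$, take a loop encircling the two strands near the chosen point. By (G1), we can choose it with length $O_R(1)$ and at distance at least $\eta/10$ from all lines. These loops have bounded overlap, again by (G1).

The loop lifts to a loop $\beta_{ij}$ in $M$. As an isometry of $\mathbb H^3$, it is a product of half-turns about lifts of $\gamma_i$ and $\gamma_j$. So its translation length satisfies $\ell_{ij}\ge2\operatorname{dist}_M(\gamma_i,\gamma_j)$.

Keep $N$ fixed. Choose a basis $\mu,\lambda$ on each cusp, and fill along $\mu+k\lambda$. As $k\to\infty$, the closed manifolds $M_k$ are hyperbolic, their volumes tend to $V$, and the lengths of the $\beta_{ij}$ tend to $\ell_{ij}$. The filling cores have length $O_N(k^{-2})$ [NZ].

Take a surface in $M_k$ far along the sequence of (T5). Let $A$ be its area, so that $|\chi|\le A$.

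Work in $\mathbb H^3/\langle\beta_{ij}\rangle$. Consider the points on lifts of the surface that are within $1/10$ of the axis and whose normal is within angle $1/10$ of the axis direction. By equidistribution, they have area at least $c\ell_{ij}A/V$.

Each lift containing such a point is a nearly geodesic plane. It separates the endpoints of the axis and contributes bounded area. Hence every homotopic surface meets every loop homotopic to $\beta_{ij}$ at least
$$c\,\ell_{ij}A/V\tag{9}$$
times.

Average over closed curves parallel and very close to the cores. By equidistribution again, we may assume that the surface meets the cores $O_N(k^{-2}A)$ times. Puncture it at those points. Each new boundary curve can be made polygonal with $O_N(k)$ unit segments. For large $k$ we thus obtain a surface in $M$ with $\chi_-+\kappa\le2A$.

Remove by surgery its null-homotopic circles of intersection with the top and bottom of $Z$. Then apply Proposition 5 to its part in $Z$. These reductions preserve the homotopy class of the closed surface, up to sphere components, because that surface is $\pi_1$-injective and $M_k$ is aspherical.

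The reduced surface has area at most $C_RA$ over the good points of $B$. Translate each $\beta_{ij}$ by a random vector of length at most $\eta/20$. The expected total number of intersections is at most $C_RA$. Comparing with (9) proves the lemma. ∎

**Lemma 12.** *There are constants $L,c_1$ such that whp $\mathcal G_0$ has a subgraph $\mathcal G$ with these properties:*

- *all degrees are $O(\sqrt N)$;*
- *at least $c_1N^2$ pairs of vertices have a common neighbour;*
- *$\operatorname{dist}_M(\gamma_i,\gamma_j)\le L$ for every edge $ij$.*

*Proof.* The degree bound for $\mathcal G_0$ follows from (4) and Chernoff's inequality.

Fix two height intervals within the range of $\frac14B$, each of length $c\sqrt N$ and at distance $c\sqrt N$ from each other. Given lines $i,j$, let $\rho_{ij}$ be the probability that a third line comes within distance $1$ of $i$ in the first interval and of $j$ in the second, both inside $\frac12B$.

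Covering the two segments by unit balls gives $\rho_{ij}\le C/N$. Choosing the third line first gives $\mathbb E\rho_{ij}\ge c/N$. So $i$ and $j$ have a common neighbour with probability at least $c$.

Changing one strand changes the number of pairs with a common neighbour by $O(N)$, outside an event of negligible probability. By Efron–Stein, whp there are at least $3c_1N^2$ such pairs. Deleting one edge destroys only $O(\sqrt N)$ of them.

By Section 4.1 and Chebyshev's inequality in each horizontal plane, whp the proportion of unit cubes in $B$ whose centre is not very good is at most $\epsilon(R)$, where $\epsilon(R)\to0$. By (1) and Cauchy–Schwarz, at most $C\sqrt{\epsilon(R)}N^{3/2}$ edges are not good. Fix $R$ large and delete them.

By Lemma 11 and (8), at most $C_RN^{3/2}/L$ good edges have hyperbolic distance greater than $L$. Fix $L$ large and delete these too. ∎

### 6.4 The volume

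Take the thick–thin decomposition of $M$. A thin component meeting some $\gamma_i$ is preserved by the covering involution. It cannot be a cusp, because the fixed set of the involution is compact. So it is a tube, and the fixed set in it is the core or two diameters. In particular, it meets at most two of the $\gamma_i$.

Let $H_i$ be the thick part of $\gamma_i$ together with the boundaries of the tubes it meets. This set is connected.

A ball of radius $r$ centred in the thick part meets $O_r(1)$ of the sets $H_i$. Indeed, each nearby tube, and each pair of nearby half-turn axes, gives a group element moving the centre a bounded distance. There are boundedly many such elements.

For each edge $ij$ of $\mathcal G$, the sets $H_i$ and $H_j$ are joined by a path of length at most $L$. To find it, take a shortest path between the geodesics and delete its initial and final portions inside tubes. If that path stays in one tube, the two sets already meet.

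The thick part is covered by $O(V)$ unit balls, and each ball accounts for $O_L(1)$ edges. On the other hand, $\mathcal G$ has at least $cN^{3/2}$ edges by Lemma 12. So $V\ge cN^{3/2}$, and (8) gives $\operatorname{vol}(K)\ge cN^{3/2}$. ∎

### 6.5 The crossing number

Take a minimal diagram of $K$, with $m=\operatorname{cr}(K)$ crossings. By recursive use of the planar separator theorem [LT], order the crossings so that each initial segment is joined to its complement by $O(\sqrt m)$ edges of the diagram.

The standard decomposition with one octahedron per crossing then gives integer chains $0=\xi_0,\xi_1,\dots,\xi_m$ such that $\xi_m$ is a fundamental cycle and
$$\|\xi_{t+1}-\xi_t\|\le C,\qquad\|\partial\xi_t\|\le C\sqrt m.$$
By Lemma 10, the sets $\Omega_t=\{u_{\xi_t}\ne0\}$ run from $\emptyset$ to $M$. They have perimeter $O(\sqrt m)$, and consecutive ones differ by volume $O(1)$.

Cover the $L$-neighbourhood of the thick part by embedded balls of a fixed radius, with bounded overlap and with embedded tenfold dilates. Call a ball *on* at time $t$ if $\Omega_t$ fills more than half of it. The relative isoperimetric inequality gives two bounds at each time:

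- $O(\sqrt m)$ pairs of intersecting balls are in different states;
- $O(\sqrt m)$ balls are between one quarter and three quarters full.

The second bound implies that $O(\sqrt m)$ balls change state at each step.

Give strand $i$ the state of one fixed ball meeting $H_i$. Each ball meets only boundedly many of the sets $H_i$ and of the connecting paths from Section 6.4. So there is $s=O(\sqrt m)$ with two properties:

- at most $s$ strands change state at each step;
- at each time, after deleting at most $s$ strands, no edge of $\mathcal G$ joins strands in different states.

For any set of strands, there is a time at which half of its members are on, up to an error $s$. Bisect recursively to depth $r$. After deleting at most $2^rs$ strands, every component of $\mathcal G$ has at most $2^{-r}n+2s$ vertices.

A deleted strand accounts for $O(N)$ pairs with a common neighbour, either as a member of the pair or as the neighbour. So Lemma 12 gives
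$$c_1N^2\le n(2^{-r}n+2s)+C2^rsN.$$
Fix $r$ with $2^{-r}<c_1/2$. Then $s\ge cN$, and hence $\operatorname{cr}(K)\ge cN^2$. This completes the proof of Theorem 1. ∎

## References

- [Ag] I. Agol, *Lower bounds on volumes of hyperbolic Haken 3-manifolds*, arXiv:math/9906182.
- [AKT] M. Ajtai, J. Komlós, G. Tusnády, *On optimal matchings*, Combinatorica 4 (1984).
- [Al] F. Al Assal, *Limits of asymptotically Fuchsian surfaces in a closed hyperbolic 3-manifold*, arXiv:2309.02164.
- [A] J. Arsuaga, T. Blackstone, Y. Diao, K. Hinson, E. Karadayi, M. Saito, *Sampling large random knots in a confined space*, J. Phys. A 40 (2007).
- [B+] M. Bucher, M. Burger, R. Frigerio, A. Iozzi, C. Pagliantini, M. B. Pozzetti, *Isometric embeddings in bounded cohomology*, J. Topol. Anal. 6 (2014).
- [BZ] Yu. Burago, V. Zalgaller, *Geometric Inequalities*, Springer, 1988.
- [CS] H. I. Choi, R. Schoen, *The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature*, Invent. Math. 81 (1985).
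- [EZ] C. Even-Zohar, *Models of random knots*, J. Appl. Comput. Topol. 1 (2017).
- [EHLN] C. Even-Zohar, J. Hass, N. Linial, T. Nowik, *The distribution of knots in the Petaluma model*, Algebr. Geom. Topol. 18 (2018).
- [J] J. Jost, *Conformal mappings and the Plateau–Douglas problem in Riemannian manifolds*, J. Reine Angew. Math. 359 (1985).
- [KM] J. Kahn, V. Marković, *Immersing almost geodesic surfaces in a closed hyperbolic three manifold*, Ann. of Math. 175 (2012).
- [La] F. Labourie, *Asymptotic counting of minimal surfaces and of surface groups in hyperbolic 3-manifolds*, Séminaire Bourbaki, 2021.
- [LT] R. Lipton, R. Tarjan, *A separator theorem for planar graphs*, SIAM J. Appl. Math. 36 (1979).
- [Ma] F. Manin, *Filling random cycles*, arXiv:2008.10761.
- [Mi] K. Millett, *Monte Carlo explorations of polygonal knot spaces*, in Knots in Hellas '98, World Scientific, 2000.
- [NZ] W. Neumann, D. Zagier, *Volumes of hyperbolic three-manifolds*, Topology 24 (1985).
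- [O] J. O'Rourke, *Complexity of random knot with vertices on sphere*, MathOverflow, 2011, with an answer by W. Thurston (cited from memory).
- [Se] A. Seppi, *Minimal discs in hyperbolic space bounded by a quasicircle at infinity*, Comment. Math. Helv. 91 (2016).
- [SW] E. Soultanis, S. Wenger, *Area minimizing surfaces in homotopy classes in metric spaces*, arXiv:2012.15530.
- [St] J. Stallings, *Topology of finite graphs*, Invent. Math. 71 (1983).
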